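\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Flow-Cut Gap for Demands on Faces Is\\ at Least $3/2$ and Less Than $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study multicommodity flows in plane graphs in which the two ends of each demand share a face. Kumar \cite{kumar22} proved that the flow-cut gap of such instances is at most about $10^8$, and asked to close the distance to the lower bound of $4/3$. We improve both bounds. The gap is at most $3-\varepsilon$ for an absolute constant $\varepsilon>0$. It is at least $3/2$, even if no face carries more than two demands. We also prove an additive generalization of the Okamura--Seymour theorem: a single non-expansive $L_1$-embedding preserves the distances on all faces with no multiplicative loss, up to an error controlled by the shortest cycles separating pairs of faces.
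\end{abstract}

\section{Introduction}
An instance of the multicommodity flow problem consists of a supply graph $G$ with edge capacities and a demand graph $H$ on the same vertices. The demands can be routed only if every cut has at least as much capacity as demand across it. This is the \textbf{cut-condition}. The \textbf{flow-cut gap} of a class of instances is the least factor by which capacities must be scaled so that every instance of the class satisfying the cut-condition becomes routable.

For planar $G$, the gap is $1$ if all demands lie on one face (Okamura and Seymour \cite{os}) or if $G+H$ is planar (Seymour \cite{seymour}). For series-parallel graphs with arbitrary demands it is exactly $2$ \cite{cjlv,lr}. Gupta et al.~\cite{gnrs} conjectured that it is bounded over all planar graphs. A recent preprint \cite{openai} proves this, with an unspecified constant.

We consider \textbf{face instances}: $G$ is drawn in the plane and the two ends of each demand lie on a common face, which may depend on the demand. This class contains the settings of both \cite{os} and \cite{seymour}. Naves and Weibel \cite{nw} bounded its gap by $\mathcal{O}(\log k)$, where $k$ is the largest number of terminals on a face. Kumar \cite{kumar20} obtained the bound $3$ in the special case where, on each face, an arc separates the sources from the sinks. In \cite{kumar22} he proved a bound of about $10^8$ for all face instances. The best lower bound reported there is $4/3$, from an example on $K_{2,3}$ due to Okamura and Seymour.

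We show that the gap of face instances lies between $3/2$ and $3-\varepsilon$ (Theorems \ref{thm:main} and \ref{thm:lower}). We do not determine its exact value. The constant $\varepsilon$ is very small and depends on the constants in two cited theorems. The bound $3$ does not use those theorems.

\section{Definitions and Preliminaries}
Let $G=(V,E)$ be a graph drawn on the sphere, with capacities $c:E\to\mathbb{R}_{\ge0}$. Demands are non-negative weights $\nu$ on pairs of vertices. In a face instance we assign each demand to a face containing its ends and write $\nu=\sum_f\nu_f$. For $S\subseteq V$, let $\delta_G(S)$ and $\delta_H(S)$ be the total capacity and the total demand across the cut $S$. A routing has \textbf{congestion} $\alpha$ if each edge $e$ carries at most $\alpha\,c(e)$.

Splitting demands at cut-vertices reduces a face instance to face instances on the blocks of $G$ and preserves the cut-condition \cite[Section 2]{kumar22}. So we assume that $G$ is 2-connected. Every face $f$ is then bounded by a cycle, with vertex set $V(f)$ and edge set $E(f)$.

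A cut is \textbf{central} if both of its sides are connected. We use the following standard facts \cite{book}. The edge set of any cut is a disjoint union of edge sets of central cuts. It suffices to check the cut-condition on central cuts. A central cut contains either zero or two edges of each face.

\begin{theorem}[Seymour \cite{seymour}]\label{thm:seymour}
If $G+H$ is planar and the cut-condition holds, then the demands can be routed fractionally with congestion $1$.
\end{theorem}

\subsection{Lengths and Cut Metrics}
For lengths $l:E\to\mathbb{R}_{\ge0}$, let $d_l$ be the shortest path distance and let $c\cdot l=\sum_e c(e)l(e)$. Our metrics may vanish on distinct points, and inequalities between metrics are pointwise. For a metric $\rho$ and weights $\nu$ on pairs, put $\ip{\rho}{\nu}=\sum_{uv}\nu(uv)\rho(u,v)$. By linear programming duality, a routing with congestion $\alpha$ exists if and only if
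\begin{equation}\label{eq:dual}
\ip{d_l}{\nu}\le\alpha\;c\cdot l\qquad\text{for all }l:E\to\mathbb{R}_{\ge0}.
\end{equation}

Let $\mathcal{C}$ be a family of cuts with positive weights, and let $\mathcal{C}(u,v)$ be the total weight of the cuts separating $u$ from $v$. Metrics of this form are exactly the $L_1$ metrics on $V$. The \textbf{load} of $\mathcal{C}$ on an edge $uv$ is $\mathcal{C}(u,v)$. We call $\mathcal{C}$ \textbf{non-expansive} if the load on every edge is at most its length, which implies $\mathcal{C}\le d_l$.

\begin{theorem}[Schrijver \cite{schrijver}]\label{thm:schrijver}
Let $f,f'$ be faces of a connected plane graph with lengths $l\ge0$. There is a non-expansive family $\mathcal{C}$ of central cuts such that $\mathcal{C}(u,v)=d_l(u,v)$ whenever $u,v\in V(f)$ or $u,v\in V(f')$.
\end{theorem}

Schrijver states this for bipartite graphs with unit lengths. Scaling and subdividing gives it for positive rational lengths, and taking limits gives it for all lengths. The cuts can be made central because splitting a cut into central ones keeps all loads and decreases no value $\mathcal{C}(u,v)$.

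\subsection{Metrics on a Face}\label{sec:chords}
Let $X$ be a finite cyclically ordered set. A \textbf{chord system} $\sigma$ on $X$ gives a non-negative weight to each pair of points, and the pairs of positive weight are its chords. It is \textbf{non-crossing} if no two chords have four distinct ends that alternate around $X$. A \textbf{gap} is the space between two consecutive points. For gaps $g,g'$, let $\sigma[g,g']$ be the total weight of the chords separating $g$ from $g'$. We write $\sigma'\preceq\sigma$ if $\sigma'[g,g']\le\sigma[g,g']$ for all gaps $g,g'$.

The demands $\nu_f$ form a chord system on $V(f)$, whose gaps are the edges of $f$. We also use chord systems on $E(f)$, whose gaps are the vertices of $f$. If $\sigma$ is a chord system on $E(f)$ and $\nu$ is one on $V(f)$, then counting crossing pairs of chords in two ways gives
\begin{equation}\label{eq:sym}
I(\sigma,\nu):=\sum_{uv}\nu(uv)\,\sigma[u,v]=\sum_{ee'}\sigma(ee')\,\nu[e,e'].
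\end{equation}

Three kinds of metric on $V(f)$ will appear.
\begin{itemize}
\item A \textbf{chord metric} has the form $R(u,v)=\sigma[u,v]$ for a chord system $\sigma$ on $E(f)$. It is non-crossing if $\sigma$ is. Every family of central cuts induces a chord metric on each face.
\item A \textbf{cycle metric} is the shortest path metric of the cycle bounding $f$, for some non-negative lengths on $E(f)$.
\item A \textbf{tree metric} is obtained by mapping the points arbitrarily into a tree with edge lengths. It satisfies the four-point condition
\[
T(w,y)+T(x,z)\le\max\{T(w,x)+T(y,z),\;T(w,z)+T(x,y)\}.
\]
\end{itemize}

The next two results are used only to pass from $3$ to $3-\varepsilon$.

\begin{theorem}[Chang et al.~\cite{spr}]\label{thm:spr}
There is a constant $\Lambda_1\ge1$ with the following property. For every connected planar graph $Q$ with positive edge lengths and every set $U$ of its vertices, there is an edge-weighted minor $M$ of $Q$ on the vertex set $U$, in which each $u\in U$ belongs to its own branch set, such that $d_Q\le d_M\le\Lambda_1d_Q$ on $U$.
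\end{theorem}

\begin{theorem}[Lee, Mendel and Moharrami \cite{lmm}]\label{thm:lmm}
There is a constant $\Lambda_2\ge1$ such that every connected edge-weighted outerplanar graph $M$ has a random tree metric $T$ on its vertices with $T\le d_M$ always and $\mathbb{E}\,T\ge d_M/\Lambda_2$.
\end{theorem}

\section{Our Contribution}
We prove the following two bounds.

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon>0$ such that every face instance satisfying the cut-condition can be routed with congestion $3-\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $k\ge1$ there is a face instance that satisfies the cut-condition and whose minimum congestion is exactly $\frac32-\frac1{2\cdot3^k}$. All its capacities and demands equal $1$, each face carries at most two demands, and the supply graph has treewidth at most $3$.
\end{theorem}

By the duality between congestion and distortion \cite{llr,gnrs}, these results can be restated as follows. Every plane graph has a non-expansive $L_1$-embedding that contracts no pair on a common face by more than $3-\varepsilon$, and this fails for every constant below $3/2$.

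Our third result removes the multiplicative loss altogether, at the price of an additive one. For distinct faces $f,f'$, let $\lambda(f,f')$ be the length of a shortest cycle separating them. For a set $\mathcal{F}$ of faces and $f\in\mathcal{F}$, put
\[
\lambda_f=\max_{f'\in\mathcal{F}\setminus\{f\}}\lambda(f,f'),
\]
with $\lambda_f=0$ if $\mathcal{F}=\{f\}$.

\begin{theorem}\label{thm:additive}
Let $G$ be a 2-connected plane graph with lengths $l\ge0$, and let $\mathcal{F}$ be a non-empty set of faces. There is a non-expansive family of cuts $\mathcal{C}$ such that, on each face $f\in\mathcal{F}$,
\[
d_l=K_f+R_f\qquad\text{and}\qquad\mathcal{C}\ge R_f,
\]
where $R_f$ is a chord metric and $K_f$ is a cycle metric of diameter at most $\lambda_f/2$. In particular, $\mathcal{C}(u,v)\ge d_l(u,v)-\lambda_f/2$ for all $u,v\in V(f)$.
\end{theorem}

For one face this is the metric form of the Okamura--Seymour theorem. The coefficient $1/2$ cannot be replaced by anything below $1/8$ (see Section \ref{sec:lower}).

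We now outline the proofs. Section \ref{sec:peel} proves Theorem \ref{thm:additive} by removing one face at a time. As in \cite{kumar22}, we work in an innermost region that is closed under shortest paths. We apply Theorem \ref{thm:schrijver} there and keep only the cuts that do not reach the boundary of the region. The key observation is that the discarded cuts induce a cycle metric on the face.

Section \ref{sec:trees} shows that one copy of the capacities pays for an arbitrary tree metric on every face. Uncrossing demands and then applying Theorem \ref{thm:seymour} is the method of \cite{nw,kumar20}. Folding a cycle onto a segment at a random point, a device also used in \cite{lmm}, retains half of every distance in expectation. Hence two copies of the capacities pay for the metrics $K_f$ and one pays for the metrics $R_f$, which gives the bound $3$.

Section \ref{sec:combine} shows that a folded cycle can carry a fraction of order $\eta$ of $R_f$ while losing only a fraction $\eta^2$ of $K_f$. Section \ref{sec:final} deduces Theorem \ref{thm:main}. Section \ref{sec:lower} contains the lower bound and can be read independently.

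\section{Peeling Off the Faces}\label{sec:peel}
A \textbf{disc} is one of the two closed regions of the sphere bounded by a cycle of $G$. An \textbf{ear} of a disc $D$ is a path of $G$ that has two distinct ends on the boundary of $D$ and is otherwise drawn outside $D$. The first lemma is a form of the uncrossing argument of Gomory and Hu \cite{gh}.

\begin{lemma}\label{lem:disc}
If $|\mathcal{F}|\ge2$, then there is a disc $D$, with boundary cycle $C$, such that:
\begin{enumerate}
\item $D$ contains exactly one face $f\in\mathcal{F}$, and $l(C)\le\lambda_f$;
\item every ear of $D$ is at least as long as one of the two arcs of $C$ between its ends.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a disc \emph{good} if there are faces $f_1\in\mathcal{F}$ inside it and $f_2\in\mathcal{F}$ outside it such that its boundary $C$ is a shortest cycle separating $f_1$ from $f_2$. Good discs exist, since the boundary of a face separates it from every other face.

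Every good disc has the second property. Indeed, an ear $P$ divides the outside into two parts. The part containing $f_2$ is bounded by $P$ and an arc $A$ of $C$. The cycle $P\cup A$ separates $f_1$ from $f_2$, so $l(P)\ge l(C)-l(A)$.

Let $D$ be a good disc containing the fewest faces of $G$. Suppose that it contains two faces $g,g'\in\mathcal{F}$. Choose a dual path from $g$ to $g'$ that crosses only edges interior to $D$, and let $\Pi$ be the set of these edges. A cycle separates $g$ from $g'$ if and only if it has an odd number of edges in $\Pi$.

Take a shortest such cycle, and replace each ear of $D$ on it by an arc of $C$ that is no longer. The result is a closed walk in $D$, of length at most $\lambda(g,g')$, that traverses edges of $\Pi$ an odd number of times. It therefore contains a cycle $Z$ separating $g$ from $g'$, and $Z$ is a shortest one. One of the two discs bounded by $Z$ lies in $D$. This disc is good and contains only one of $g,g'$, which contradicts the choice of $D$.

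So $f_1$ is the only face of $\mathcal{F}$ in $D$, and $l(C)=\lambda(f_1,f_2)\le\lambda_{f_1}$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $f$ and $o$ be distinct faces of a 2-connected plane graph. Let $\mathcal{A}$ be a non-expansive family of central cuts with $\mathcal{A}=d_l$ on $V(f)$, and let $\mathcal{K}$ consist of the cuts of $\mathcal{A}$ that contain an edge of $o$. Then $\mathcal{K}$ induces a cycle metric on $V(f)$.
\end{lemma}

\begin{proof}
For $e\in E(f)$, let $m(e)$ be the load of $\mathcal{K}$ on $e$. Fix distinct $x,y\in V(f)$ and let $A_1,A_2$ be the two arcs of $f$ between them. Then $m(A_i)=\mathcal{K}(x,y)+2w_i$, where $w_i$ is the weight of the cuts of $\mathcal{K}$ that have two edges in $A_i$. It suffices to show that $w_1=0$ or $w_2=0$, since then $\mathcal{K}(x,y)=\min\{m(A_1),m(A_2)\}$.

Suppose that both are positive. For $i=1,2$, choose a cut counted in $w_i$ and let $S_i$ be its side containing neither $x$ nor $y$. The set $S_i$ is connected, and it contains both an inner vertex of $A_i$ and a vertex of $o$.

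Let $P$ be a shortest $x,y$ path. The total load of $\mathcal{A}$ on $P$ is at most $l(P)=\mathcal{A}(x,y)$. Hence $P$ crosses no cut of $\mathcal{A}$ that fails to separate $x$ from $y$, and so $P$ avoids $S_1\cup S_2$.

Close $P$ to a Jordan curve $J$ by an arc drawn through the face $f$. The two parts into which this arc divides $f$ lie on different sides of $J$. Each $S_i$ is connected, misses $J$, and touches the part incident with $A_i$. Thus $S_1$ and $S_2$ lie on different sides of $J$. But they can be joined through the interior of $o$, which is disjoint from $J$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:additive}]
We use induction on $|\mathcal{F}|$. If $\mathcal{F}=\{f\}$, take $\mathcal{C}$ from Theorem \ref{thm:schrijver}, with $R_f=d_l$ and $K_f=0$.

Otherwise, let $D$, $C$ and $f$ be given by Lemma \ref{lem:disc}, and let $G_D$ be the subgraph drawn in $D$. Its faces are the faces of $G$ in $D$ and one further face $o$, bounded by $C$. All of them are bounded by cycles, so $G_D$ is 2-connected. By the second property in Lemma \ref{lem:disc}, distances in $G_D$ agree with distances in $G$.

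Apply Theorem \ref{thm:schrijver} to $G_D$ and the faces $f,o$. Divide the resulting family into the cuts $\mathcal{K}$ that contain an edge of $C$ and the remaining cuts $\mathcal{R}$. Let $K_f$ and $R_f$ be the metrics they induce on $V(f)$. Then $d_l=K_f+R_f$ on $V(f)$, and $R_f$ is a chord metric. By Lemma \ref{lem:cycle}, $K_f$ is a cycle metric. Each cut of $\mathcal{K}$ contains two edges of $C$, so the total weight of $\mathcal{K}$ is at most $l(C)/2\le\lambda_f/2$. This bounds the diameter of $K_f$.

Each cut of $\mathcal{R}$ has all of $C$ on one side. Adding the vertices outside $D$ to that side gives a cut of $G$ with the same edges. We regard $\mathcal{R}$ in this way as a family of cuts of $G$. Let $l'\ge0$ be obtained from $l$ by subtracting the load of $\mathcal{R}$.

\begin{claim}\label{clm:same}
If $u$ and $v$ are not in the interior of $D$, then $d_{l'}(u,v)=d_l(u,v)$.
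\end{claim}

\begin{proof}
The family $\mathcal{K}$ is non-expansive in $G_D$ with respect to $l'$. Hence a path of $G_D$ with ends $x,y$ on $C$ has $l'$-length at least $\mathcal{K}(x,y)$. This equals $d_l(x,y)$, because no cut of $\mathcal{R}$ separates $x$ from $y$. Any $u,v$ path consists of such paths and of edges outside $D$, whose lengths have not changed. So $d_{l'}(u,v)\ge d_l(u,v)$. The reverse inequality follows from $l'\le l$.
\end{proof}

Apply the induction hypothesis to $G$, $l'$ and $\mathcal{F}\setminus\{f\}$, and let $\mathcal{C}'$ be the resulting family. All faces of $\mathcal{F}\setminus\{f\}$ lie outside $D$, so their metrics are unchanged by Claim \ref{clm:same}. None of the numbers $\lambda_{f'}$ has increased. The family $\mathcal{C}=\mathcal{C}'\cup\mathcal{R}$ is non-expansive with respect to $l$ and has the required properties.
\end{proof}

\section{Uncrossing Against a Tree Metric}\label{sec:trees}

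\begin{lemma}\label{lem:uncross}
Let $\sigma$ be a chord system and $T$ a tree metric on the same cyclically ordered set. There is a non-crossing chord system $\sigma'\preceq\sigma$ with $\ip{T}{\sigma'}\ge\ip{T}{\sigma}$.
\end{lemma}

\begin{proof}
The chord systems $\sigma'\preceq\sigma$ with $\ip{T}{\sigma'}\ge\ip{T}{\sigma}$ form a non-empty compact set. Choose one that minimizes $\sum_{g,g'}\sigma'[g,g']$.

Suppose that it has chords $wy$ and $xz$, where $w,x,y,z$ are distinct and appear in this cyclic order. By the four-point condition and symmetry, we may assume $T(w,y)+T(x,z)\le T(w,x)+T(y,z)$. Remove a small weight from each of $wy,xz$ and add it to each of $wx,yz$. This does not decrease $\ip{T}{\sigma'}$. The value $\sigma'[g,g']$ strictly decreases if the two gaps split $\{w,x\}$ from $\{y,z\}$, and is unchanged otherwise. This contradicts minimality.
\end{proof}

\begin{lemma}\label{lem:pay}
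Suppose that a face instance satisfies the cut-condition, and let $l\ge0$. If $T_f\le d_l$ is a tree metric on $V(f)$ for every face $f$, then $\sum_f\ip{T_f}{\nu_f}\le c\cdot l$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:uncross} to each pair $\nu_f,T_f$ to obtain $\nu'_f$, and put $\nu'=\sum_f\nu'_f$. A central cut that meets $f$ does so in two edges $e,e'$, and $\nu'_f[e,e']\le\nu_f[e,e']$. Hence $\nu'$ satisfies the cut-condition. The new demands can be drawn inside their faces without crossings, so Theorem \ref{thm:seymour} routes them with congestion $1$. By \eqref{eq:dual},
\[
c\cdot l\ge\ip{d_l}{\nu'}\ge\sum_f\ip{T_f}{\nu'_f}\ge\sum_f\ip{T_f}{\nu_f}.\qedhere
\]
\end{proof}

From now on, let $\Lambda=\Lambda_1\Lambda_2$.

\begin{lemma}\label{lem:laminar}
For every chord metric $R$ on $V(f)$ and every chord system $\nu$ on $V(f)$, there is a non-crossing chord metric $L\le R$ with $\ip{L}{\nu}\ge\ip{R}{\nu}/\Lambda$.
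\end{lemma}

\begin{proof}
Let $\sigma$ be a chord system on $E(f)$ that defines $R$. Draw the boundary of $f$ as a circle. Draw each chord $ee'$ of $\sigma$ as a straight segment between interior points of $e$ and $e'$, in general position. Let $Q$ be the planar graph whose vertices are the resulting cells, where two cells adjacent across the chord $ee'$ are joined by an edge of length $\sigma(ee')$.

A path in $Q$ must cross every chord that separates its ends. A generic straight segment between two cells crosses exactly these chords, once each. Thus $R(u,v)$ is the distance in $Q$ between the cells containing $u$ and $v$.

Let $U$ be the set of cells that contain a vertex of $f$. Adding a new vertex adjacent to all of $U$ keeps $Q$ planar. The same is then true of the minor given by Theorem \ref{thm:spr}, so this minor is outerplanar. Apply Theorem \ref{thm:lmm} to it, divide by $\Lambda_1$, and choose an outcome that is at least as good for $\nu$ as the average. We obtain a tree metric $T\le R$ on $V(f)$ with $\ip{T}{\nu}\ge\ip{R}{\nu}/\Lambda$.

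The tree need not respect the cyclic order, so we uncross twice. Lemma \ref{lem:uncross} gives a non-crossing $\nu'\preceq\nu$ with $\ip{T}{\nu'}\ge\ip{T}{\nu}$. Since $\nu'$ is non-crossing, $(e,e')\mapsto\nu'[e,e']$ is a tree metric on $E(f)$. Applying Lemma \ref{lem:uncross} to this metric and $\sigma$ gives a non-crossing $\sigma'\preceq\sigma$ with $I(\sigma',\nu')\ge I(\sigma,\nu')$. By \eqref{eq:sym},
\[
\ip{T}{\nu}\le\ip{T}{\nu'}\le I(\sigma,\nu')\le I(\sigma',\nu')\le I(\sigma',\nu).
\]
The metric $L(u,v)=\sigma'[u,v]$ has the required properties.
\end{proof}

\section{Combining a Cycle with a Tree}\label{sec:combine}
A random fold of a cycle sometimes brings a pair of points very close together. In those outcomes a small perturbation of either sign increases their distance. In all other outcomes the two signs cost nothing on average. Averaging over two signs is a familiar device, used for instance in \cite{openai}. Here the perturbation is a tree, and the result must again be a tree.

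We use the standard coding of a tree by a function. If $F$ is a bounded function on an interval, then
\begin{equation}\label{eq:contour}
F(x)+F(y)-2\inf_{[x,y]}F
\end{equation}
is a tree metric on any finite set of points. Indeed, it is the integral over $t$ of the sum of the cut metrics of the maximal intervals on which $F>t$, and all these intervals form a laminar family. It is at least $|F(x)-F(y)|$.

\begin{lemma}\label{lem:combine}
Let $K$ be a cycle metric and $L$ a non-crossing chord metric on $V(f)$. There is a random tree metric $T$ with $T\le K+L$ always and, for every $\eta\in[0,1]$,
\[
\mathbb{E}\,T\ \ge\ \frac{1-\eta^2}{2}\,K+\frac{\eta}{3}\,L .
\]
\end{lemma}

\begin{proof}
If $K=0$, take $T=L$. Otherwise, view the boundary of $f$ as a circle and spread the lengths defining $K$ uniformly along its edges. Draw the chords of $L$ disjointly, with distinct ends in the interiors of the corresponding edges. This extends $L$ to all points of the circle other than the chord ends, which we ignore in what follows.

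Choose a point $u$ uniformly with respect to length, and let $u'$ be antipodal to it. With probability one, neither point is a vertex or a chord end. They divide the circle into two arcs $A_1,A_2$. Let $\phi(x)$ be the distance from $u$ to $x$ along the circle, and put $\Delta(x,y)=|\phi(x)-\phi(y)|$. Then $\Delta\le K$.

Write $L=L_0+L_1+L_2$. Here $L_0$ comes from the chords separating $u$ from $u'$, and for $i=1,2$ the metric $L_i$ comes from the chords with both ends in $A_i$.

\begin{claim}\label{clm:signs}
For each $i\in\{0,1,2\}$ there are tree metrics $T_i^+,T_i^-\le\Delta+L_i$ on $V(f)$ such that $\frac12(T_i^++T_i^-)\ge\max\{\Delta,L_i\}$.
\end{claim}

\begin{proof}
Let $q(x)=L_i(u,x)$ and $F^\pm=q\pm\phi$. Then
\begin{equation}\label{eq:signs}
\tfrac12|F^+(x)-F^+(y)|+\tfrac12|F^-(x)-F^-(y)|=\max\{\Delta(x,y),|q(x)-q(y)|\}.
\end{equation}

For $i=0$ the chords are nested, so $L_0(x,y)=|q(x)-q(y)|$. We take $T_0^\pm(x,y)=|F^\pm(x)-F^\pm(y)|$.

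Now let $i=1$; the case $i=2$ is symmetric. Here $q$ vanishes on $A_2$, and $q(x)=L_1(u',x)$ as well. For vertices $x,y$, let $J^+$ be the arc between them that avoids $u$, and let $J^-$ be the arc between them that avoids $u'$. Define
\[
T_1^\pm(x,y)=F^\pm(x)+F^\pm(y)-2\inf_{J^\pm}F^\pm .
\]
These have the form \eqref{eq:contour} after the circle is cut at $u$ and at $u'$ respectively, so they are tree metrics.

For the upper bound, note that the chords are disjoint. Hence $\min_{J^\pm}q$ is the weight of the chords of $L_1$ that separate both $x$ and $y$ from $u$ and $u'$. This gives
\begin{equation}\label{eq:q}
q(x)+q(y)-2\min_{J^\pm}q=L_1(x,y).
\end{equation}
On $J^\pm$ the function $\pm\phi$ attains its minimum at an end. The infimum of a sum is at least the sum of the infima, so $T_1^\pm\le L_1+\Delta$.

For the lower bound, the average of $T_1^+$ and $T_1^-$ is at least the quantity in \eqref{eq:signs}. This suffices if $x$ or $y$ lies in $A_2$, because then $L_1(x,y)=|q(x)-q(y)|$. If both lie in $A_1$, then $J^+=J^-$. Bound both infima from above by the values at one minimizer of $q$ on this arc. The terms in $\phi$ cancel, and \eqref{eq:q} gives $T_1^+(x,y)+T_1^-(x,y)\ge2L_1(x,y)$.
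\end{proof}

Let $T$ be a uniformly random one of the six metrics $T_i^\pm$. Then $T\le K+L$. By Claim \ref{clm:signs}, the expectation of $T$ given $u$ is at least
\[
\frac13\sum_{i=0}^2\max\{\Delta,L_i\}\ge\max\{\Delta,L/3\}.
\]

Fix vertices $x,y$ and put $a=K(x,y)$ and $b=L(x,y)/3$. If the shorter arc between $x$ and $y$ contains neither $u$ nor $u'$, then $\Delta(x,y)=a$. Otherwise it almost surely contains exactly one of them, at a uniform position, and $\Delta(x,y)$ is uniform on $[0,a]$. Therefore
\[
\mathbb{E}\,T(x,y)\ge\int_0^1\max\{at,b\}\,dt\ge\eta b+\int_\eta^1at\,dt=\eta b+\frac{1-\eta^2}{2}\,a.\qedhere
\]
\end{proof}

\section{Putting the Bounds Together}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We verify \eqref{eq:dual}. Fix lengths $l$, apply Theorem \ref{thm:additive} to the set of all faces, and put
\[
W=c\cdot l,\qquad X=\sum_f\ip{K_f}{\nu_f},\qquad Y=\sum_f\ip{R_f}{\nu_f}.
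\]
Then $\ip{d_l}{\nu}=X+Y$.

Let $w_S$ be the weight of the cut $S$ in $\mathcal{C}$. Since $\mathcal{C}$ is non-expansive and the cut-condition holds,
\begin{equation}\label{eq:first}
Y\le\ip{\mathcal{C}}{\nu}=\sum_Sw_S\,\delta_H(S)\le\sum_Sw_S\,\delta_G(S)\le W.
\end{equation}

For each face, Lemma \ref{lem:laminar} gives a non-crossing $L_f\le R_f$ with $\ip{L_f}{\nu_f}\ge\ip{R_f}{\nu_f}/\Lambda$. Lemma \ref{lem:combine} then gives a random tree metric $T_f\le K_f+L_f\le d_l$. Apply Lemma \ref{lem:pay} to every outcome and take expectations. We get
\begin{equation}\label{eq:second}
\frac{1-\eta^2}{2}\,X+\frac{\eta}{3\Lambda}\,Y\le W .
\end{equation}

Choose $\eta=1/(6\Lambda)$, so that $\eta/(3\Lambda)=2\eta^2$ and $5\eta^2<1$. By \eqref{eq:second} and then \eqref{eq:first},
\[
(1-\eta^2)(X+Y)\le2W+(1-5\eta^2)Y\le(3-5\eta^2)W .
\]
Since $(3-5\eta^2)/(1-\eta^2)\le3-2\eta^2$, the theorem holds with $\varepsilon=2\eta^2=1/(18\Lambda^2)$.
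\end{proof}

Taking $L_f=0$ and $\eta=0$ instead gives $X\le2W$. This yields congestion $3$ without Theorems \ref{thm:spr} and \ref{thm:lmm}.

\section{The Lower Bound}\label{sec:lower}
Consider $K_{2,3}$ with parts $\{s,t\}$ and $\{x,y,z\}$ and unit capacities. The example of Okamura and Seymour places unit demands on $st$, $xy$, $yz$ and $xz$. If a set $S$ contains $i$ vertices of the first part and $j$ of the second, then
\begin{equation}\label{eq:k23}
\begin{split}
\delta_G(S)-\delta_H(S)&=i(3-j)+j(2-i)-i(2-i)-j(3-j)\\
&=(i-j)(i-j+1)\ge0 .
\end{split}
\end{equation}
With unit lengths, \eqref{eq:k23} shows that in any non-expansive $L_1$-embedding the four demand pairs have total distance at most $6$. Their total distance in the graph is $8$, so one of them loses at least $1/2$. Here $\lambda_f=4$ for all three faces, which justifies the remark after Theorem \ref{thm:additive}.

We amplify this example by substituting it for its own edges. Such recursions give the lower bound of $2$ for series-parallel graphs \cite{lr,csw}. There, a copy of $K_{2,n}$ is attached at $s$ and $t$. This does not give face instances even for $n=3$, because the rest of the graph separates the two outer middle vertices. We attach each copy at $x$ and $z$ instead. The pair $st$ then stays on an inner face of the copy.

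\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $(G_0,H_0)$ consist of one supply edge and one parallel demand. All capacities and demands are $1$. To obtain $(G_{k+1},H_{k+1})$, keep the demands of $H_k$ and treat every supply edge $xz$ of $G_k$ as follows:
\begin{itemize}
\item delete $xz$ and add three new vertices $s,t,y$;
\item join each of $s,t$ to each of $x,y,z$ by a supply edge;
\item add the demands $xy$, $yz$ and $st$.
\end{itemize}
Draw the cycle $xszt$ close to the deleted edge, with the path $syt$ inside it.

Every old face keeps its old vertices and its demands. The new face $xsyt$ receives the demands $xy$ and $st$, and the new face $zsyt$ receives $yz$. So each $(G_k,H_k)$ is a face instance with at most two demands per face. Attaching the bags $\{x,z,s,t\}$ and $\{s,t,y\}$ for each replaced edge extends a tree decomposition, so the treewidth of $G_k$ is at most $3$.

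We check the cut-condition by induction. Fix a cut of $G_{k+1}$ and a replaced edge $xz$. By \eqref{eq:k23}, the number of its six new supply edges across the cut, minus the number of its three new demands across the cut, is at least $1$ if the cut separates $x$ from $z$, and at least $0$ otherwise. Summing over the edges of $G_k$ reduces the cut-condition for $(G_{k+1},H_{k+1})$ to that for $(G_k,H_k)$.

Give all $6^k$ edges of $G_k$ length $1$, and let $N_k$ be the sum of the distances between the ends of the demands. One step of the construction doubles all distances between old vertices. It also adds $3\cdot6^k$ demands whose ends are at distance $2$. Hence $N_0=1$ and $N_{k+1}=2N_k+6^{k+1}$, which gives $N_k=\frac32\cdot6^k-\frac12\cdot2^k$. By \eqref{eq:dual}, every routing has congestion at least
\[
\alpha_k=\frac{N_k}{6^k}=\frac32-\frac1{2\cdot3^k}.
\]

Finally, this congestion is attained. This is clear for $k=0$. Given a routing of $(G_k,H_k)$ with congestion $\alpha_k$, send the flow on each edge $xz$ half through $s$ and half through $t$. Do the same for the demands $xy$ and $yz$. Send an amount $\alpha_k/3$ of the demand $st$ through $y$, and an amount $(3-\alpha_k)/6$ through each of $x$ and $z$. Every new edge then carries at most $1+\alpha_k/3=\alpha_{k+1}$.
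\end{proof}

\section{Conclusions}
We have shown that the flow-cut gap of face instances is at least $3/2$ and strictly less than $3$. Its exact value remains open. We know of no instance with gap above $3/2$, and we suspect that this is the right answer. The first open case is that of two demands per face. There Theorem \ref{thm:lower} gives the lower bound $3/2$, and two applications of Theorem \ref{thm:seymour} give the upper bound $2$.

Our upper bound is wasteful in one evident place. The cuts built for a face in Section \ref{sec:peel} may pass through faces that were removed earlier, and \eqref{eq:first} takes no credit for the demands they separate there. If these cuts could be chosen to recover half of every $K_f$, the same argument would give the bound $2$.

\end{document}
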